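\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D'}
\newcommand{\Res}{\mathcal R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Cubic NLS in $L^p$-based Sobolev spaces]{Global well-posedness for the cubic nonlinear Schr\"odinger equation in $L^p$-based Sobolev spaces: the sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one dimensional cubic nonlinear Schr\"odinger equation, focusing or defocusing, is globally well-posed for initial data in $W^{s,p}(\R)$, $2<p\le\infty$, if and only if $s>-1/p$. In particular, no smoothness is needed when $p$ is finite. The proof uses the Lax pair and the maximum principle in the spectral parameter.
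\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+u_{xx}=\sigma|u|^2u,\qquad u(0,x)=u_0(x),\qquad u:\R\times\R\to\mathbb C,
\end{equation}
in the defocusing ($\sigma=1$) and focusing ($\sigma=-1$) cases, for data that decay slowly or not at all. Schwartz data give global solutions, which remain Schwartz and depend continuously on the data in every $H^k$, see \cite{Caz}. We call them Schwartz solutions.

The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ singles out the index $s=\frac1p-1$ in the scale $W^{s,p}$. For $p>2$ there is an obstruction above this index. A wave train of height one, frequency $N$ and length $N$ passes a given point in unit time, and turns the phase of whatever it passes by an angle of order one. Its $W^{s,p}$ norm is about $N^{s+1/p}$. So one cannot expect well-posedness unless $s>-1/p$.

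For $p=2$, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved global well-posedness in the whole range $s>-1/2$. Dodson, Soffer and Spencer \cite{DSS} proved it for the defocusing equation in $W^{2n+2,4n+2}$, $n=0,1,2,\dots$. Schippa \cite{Sch} and Klaus \cite{K1} lowered the regularity by working in modulation spaces, and Hyakuna \cite{Hy} treated $L^p$ for $2\le p<13/6$. Recently Klaus \cite{K2} proved global well-posedness of the defocusing equation in the modulation space $M_{\infty,1}$, which contains $W^{s,p}$ when $p\geq 2$ and $s>1-\frac1p$. Kotani, Wang, Xu and Zhang \cite{KWXZ} treated both signs in $M^5_{\infty,1}$, which requires five more derivatives.

Here we show that the wave train is the only obstruction.

\begin{theorem}\label{t1}
Let $\sigma=\pm1$ and $2<p\le\infty$. Then \eqref{nls} is globally well-posed for initial data in $W^{s,p}(\R)$ if and only if $s>-1/p$, in the following sense.

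{\rm(a)} Let $s>-1/p$. To each $u_0\in W^{s,p}$ corresponds a unique $u\in C(\R;\D)\cap L^2_{\loc}(\R^2)$ with this property: if the initial values of Schwartz solutions $u_j$ are bounded in $W^{s,p}$ and converge to $u_0$ in $\D$, then $u_j(t)\to u(t)$ in $\D$, locally uniformly in $t$. For all $T>0$ and $0<\epsilon<\min(1,s+\frac1p)$, the map $u_0\mapsto u$ is uniformly continuous from bounded subsets of $W^{s,p}$ into $C([-T,T];X^\epsilon)$.

{\rm(b)} Let $s\le-1/p$. For every $T>0$ and every Schwartz solution $v$, there are Schwartz solutions $u_j$ such that $u_j(0)\to v(0)$ in $W^{s,p}$, but $u_j(t)\to-v(t)$ in $\D$ for all $t\ge T$.
\end{theorem}

\begin{definition}
Let $\|f\|_{W^{s,p}}=\|(1-\partial_x^2)^{s/2}f\|_{L^p}$. Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic $N\ge1$ let $P_{\le N}$ have symbol $\chi(\xi/N)$, and let $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. Set
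\begin{equation}
\|f\|_{[\ell]}=\sup_{|I|=\ell}\|f\|_{L^2(I)},\qquad \|f\|_{X^\epsilon}=\sup_{N\ge1}N^{\epsilon-1/2}\|P_Nf\|_{[N]},
\end{equation}
where $I$ runs over intervals and $\|f\|_{[\infty]}=\|f\|_{L^2}$.
\end{definition}

By H\"older's inequality, $\|P_Nf\|_{[N]}\le N^{1/2-1/p}\|P_Nf\|_{L^p}$. Hence
\begin{equation}\label{embed}
W^{s,p}\subset X^\epsilon\qquad\text{for }2\le p\le\infty,\quad\epsilon\le s+\tfrac1p.
\end{equation}
Even the linear flow does not preserve $W^{s,p}$ when $p>2$. The space $X^\epsilon$, however, is preserved by \eqref{nls}, and Theorem \ref{t1}(a) is a consequence of the next result.

\begin{theorem}\label{t2}
Let $\sigma=\pm1$ and $0<\epsilon<1$. The flow of \eqref{nls} on Schwartz functions has a unique extension $S(t):X^\epsilon\to X^\epsilon$, $t\in\R$, such that:

{\rm(i)} If $\|u_0\|_{X^\epsilon}\le A$ and $u(t)=S(t)u_0$, then
\begin{equation}\label{bound}
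\sup_{|t|\le T}\|u(t)\|_{X^\epsilon}+\sup_{y}\|u\|_{L^2([-T,T]\times[y,y+1])}\le C(A,T,\epsilon).
\end{equation}

{\rm(ii)} If $u_{0,j}$ is bounded in $X^\epsilon$ and converges to $u_0$ in $\D$, then $S(t)u_{0,j}\to S(t)u_0$ in $\D$, locally uniformly in $t$.

The maps $S(t)$ form a group. For $0<\epsilon'<\epsilon$, the map $(t,u_0)\mapsto S(t)u_0$ is uniformly continuous on bounded subsets of $\R\times X^\epsilon$, with distances measured in $X^{\epsilon'}$. If $\epsilon>2/3$, then $u\in C(\R;L^3_{\loc})$ and \eqref{nls} holds in the sense of distributions.
\end{theorem}

\begin{remark}
Theorem \ref{t2} covers all of $L^p$, $2\le p<\infty$, and all bounded H\"older continuous functions, for both signs. In the scale $W^{s,p}$ it gains a full derivative over \cite{K2}. It does not contain that result, since $M_{\infty,1}$ lies in no $X^\epsilon$.
\end{remark}

The proof has three steps. First we cut off the data at distance $L$. The mass is then of order $L$, which by itself controls the Jost solutions only for spectral parameters $|\kappa|\gg L$. A minimum principle improves this to $|\kappa|\gg L^{1-\alpha}$ for some $\alpha>0$. Second, for $|\kappa|\ll L$ the cutoff has an exponentially small effect at the origin. The two ranges overlap, and the Phragm\'en--Lindel\"of principle shows that doubling $L$ changes the Jost solutions by a summable amount. Third, a local conservation law turns this into a bound in $X^\epsilon$.

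The Lax pair is that of Zakharov and Shabat \cite{ZS}. Applying the Phragm\'en--Lindel\"of principle to a quotient of fundamental solutions is familiar from Borg--Marchenko theorems \cite{Ben,FKRS}. The positive density $w$ below appears, for $\sigma=1$, in \cite{K2}. Isolating a frequency band by subtracting conservation laws at two spectral parameters comes from \cite{KVZ}, and microscopic laws of this kind are central in \cite{HKV}. Part (b) is related to the phase decoherence in \cite{CCT,GO}.

\begin{remark}
As in \cite{HKV}, solutions are defined as limits of Schwartz solutions, and uniqueness refers to this class. For $\epsilon\le2/3$ we do not claim that $|u|^2u$ is locally integrable. The data of \cite{DSS} lie in $X^\epsilon$ for every $\epsilon<1$, and by density any continuous solution map for those data agrees with $S$. Unlike \cite{DSS}, we rely on complete integrability.
\end{remark}

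\section{Local estimates}
We work with $q=u/\sqrt2$ and $r=\sigma\bar q$, so that \eqref{nls} reads $iq_t+q_{xx}=2q^2r$. In this section time plays no role. The letters $N,\lambda,L$ denote dyadic numbers $\ge1$, and $\chi_y=\chi(\cdot-y)$.

Convolution with an $L^1$ function is bounded for each norm $\|\cdot\|_{[\ell]}$. By covering and by Bernstein's inequality,
\begin{equation}\label{basic}
\|P_Nq\|_{[\ell]}\lesssim(\ell+N)^{1/2}N^{-\epsilon}\|q\|_{X^\epsilon},\qquad\|P_Nq\|_{L^\infty}\lesssim N^{1-\epsilon}\|q\|_{X^\epsilon}.
\end{equation}
Closed balls of $X^\epsilon$ are compact in $H^s_{\loc}$ for $s<\epsilon-\frac12$. On such a ball, convergence in $\D$, in $\mathcal S'$ and in $H^s_{\loc}$ are equivalent.

For a parameter $\frac12<\tau<1$, we measure the size of $q$ near $y$ at scale $1/\lambda$ by
\begin{equation}
a_\lambda(y)=a_\lambda[q](y)=\lambda^{-1/2}\sum_{N\ge\lambda}(N/\lambda)^{\tau-1}\|\langle\lambda(x-y)\rangle^{-2}P_{\le N}q\|_{L^2_x}.
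\end{equation}
Directly from the definition, $a_\lambda(y')\lesssim\langle\lambda(y-y')\rangle^2a_\lambda(y)$, $a_{2\lambda}\lesssim a_\lambda$, and $\sup a_\lambda\lesssim\sup a_{2\lambda}$. Also, for $0<\ell\le\infty$,
\begin{equation}\label{env}
\lambda^{1/2}\|a_\lambda\|_{[\ell]}\lesssim\sum_{N\ge\lambda}(N/\lambda)^{\tau-1/2}N^{-1/2}\|P_{\le N}q\|_{[\ell]},\qquad\sup a_\lambda\lesssim\lambda^{1/2}\|a_\lambda\|_{[1/\lambda]}.
\end{equation}

\begin{lemma}\label{l1}
Let $0<\epsilon<1$, $\|q\|_{X^\epsilon}\le A$ and $q_L=\chi(x/L)q$. With constants depending on $A,\epsilon,\tau$,
\begin{equation}\label{trunc}
\|q_L\|_{X^\epsilon}\lesssim1,\qquad\|P_Nq_L\|_{L^2}\lesssim(L+N)^{1/2}N^{-\epsilon}.
\end{equation}
If $\tau-\frac12<\epsilon<\frac12$, then
\begin{gather}
\sup a_\lambda\lesssim\lambda^{-\epsilon},\qquad\lambda^{1/2}\|a_\lambda\|_{[\ell]}\lesssim(\ell/\lambda)^{1/2}+\lambda^{-\epsilon},\label{a2}\\
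\lambda^{1/2}\|a_\lambda[q_L]\|_{L^2}\lesssim(L/\lambda)^{1/2}+\lambda^{-\epsilon},\label{aL}\\
\sup_{|I|=\lambda}\lambda\int_Ia_\lambda^4\,dy\lesssim\lambda^{-4\epsilon}.\label{a4}
\end{gather}
\end{lemma}

\begin{proof}
Write $P_Nq_L=\sum_{N'}P_N(\chi(x/L)P_{N'}q)$. The terms with $N'\sim N$ are estimated by \eqref{basic}. In the others, only frequencies $\gtrsim\max(N,N')$ of $\chi(x/L)$ contribute. That part of $\chi(x/L)$ has $L^2$ norm $O(\max(N,N')^{-5})$, uniformly in $L$, while $\|P_{N'}q\|_{L^\infty}\lesssim N'$. This proves \eqref{trunc}.

For $\epsilon<\frac12$ we have $\|P_{\le N}q\|_{[\ell]}\lesssim\ell^{1/2}+N^{1/2-\epsilon}$ and $\|P_{\le N}q_L\|_{L^2}\lesssim L^{1/2}+N^{1/2-\epsilon}$. So \eqref{a2} and \eqref{aL} follow from \eqref{env}.

For \eqref{a4}, use $a_\lambda\le\sum_Na_\lambda[P_Nq]$. If $N\le\lambda$, then $\lambda^{1/2}\|a_\lambda[P_Nq]\|_{[\lambda]}\lesssim N^{-\epsilon}$ and $\sup a_\lambda[P_Nq]\lesssim N^{1-\epsilon}/\lambda$. If $N>\lambda$, both quantities are $\lesssim(N/\lambda)^{\tau-1/2}N^{-\epsilon}$. Therefore
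\[
\lambda^{1/4}\|a_\lambda\|_{L^4(I)}\lesssim\sum_{N\le\lambda}(N/\lambda)^{1/2}N^{-\epsilon}+\sum_{N>\lambda}(N/\lambda)^{\tau-1/2}N^{-\epsilon}\lesssim\lambda^{-\epsilon}.\qedhere
\]
\end{proof}

Next we solve the Riccati equation
\begin{equation}\label{ric}
m_x+2\kappa m=r-qm^2.
\end{equation}
Let $\Res_\kappa f(x)=(2\kappa+\partial_x)^{-1}f(x)=\int_0^\infty e^{-2\kappa y}f(x-y)\,dy$.

\begin{lemma}\label{l2}
There is $\delta=\delta(\tau)>0$ with the following property. Suppose $\lambda\le\re\kappa<2\lambda$, $D=|\kappa|/\re\kappa$, and $D\sup a_\lambda\le\delta$. Then \eqref{ric} has a solution $m=m[q]$ with
\begin{equation}\label{mbound}
|m|\lesssim Da_\lambda,\qquad|m-\Res_\kappa r|\lesssim(Da_\lambda)^3.
\end{equation}
For real $\kappa$, these bounds also hold with the modulus $|f(y)|$ replaced by $\|\chi f(y+\cdot/\lambda)\|_{H^\tau}$. On the set of $q$ satisfying the hypothesis, $q\mapsto m[q]$ is injective. It is continuous from $H^{\tau-1}_{\loc}$ to $C_{\loc}$, uniformly for $\kappa$ in bounded sets.
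\end{lemma}

\begin{proof}
Let $\xi=2\im\kappa/\lambda$. Replace $q$ by $\lambda^{-1}e^{-i\xi x}q(x/\lambda)$ and $m$ by $e^{i\xi x}m(x/\lambda)$. This turns $\kappa$ into $\re\kappa/\lambda\in[1,2)$. Multiplication by $e^{-i\xi x}$ has norm $\lesssim D$ on $H^{\tau-1}$. So by Littlewood--Paley decomposition the new potential satisfies
\[
\|\chi_yq\|_{H^{\tau-1}}\lesssim b(y):=Da_\lambda(y/\lambda),\qquad b(y')\lesssim\langle y-y'\rangle^2b(y).
\]
Since $\frac12<\tau<1$, the space $H^\tau$ is an algebra contained in $L^\infty$, and it acts on $H^{\tau-1}$ by multiplication. Also,
\[
\|\chi_y\Res_\kappa f\|_{H^\tau}\lesssim\int e^{-|y-y'|}\|\chi_{y'}f\|_{H^{\tau-1}}\,dy'.
\]
If $\|\chi_ym\|_{H^\tau}\le Cb(y)$ for all $y$, it follows that $\|\chi_y\Res_\kappa(qm^2)\|_{H^\tau}\lesssim C^2b(y)^3$. Thus for $C$ large and $\delta$ small, $m\mapsto\Res_\kappa(r-qm^2)$ preserves this set, and is a contraction on it for the norm $\sup_y\|\chi_ym\|_{H^\tau}$. The fixed point obeys the stated bounds.

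For two potentials, $d(y)=\|\chi_y(m-\tilde m)\|_{H^\tau}$ satisfies
\[
d(y)\lesssim\int e^{-|y-y'|}\big(\|\chi_{y'}(q-\tilde q)\|_{H^{\tau-1}}+\delta^2d(y')\big)\,dy'.
\]
Hence $\sup_ye^{-|y|/2}d(y)\lesssim\int e^{-|y|/2}\|\chi_y(q-\tilde q)\|_{H^{\tau-1}}dy$, which gives continuity. Finally, if $m=\tilde m$, then $r-\tilde r=(q-\tilde q)m^2$. Multiplication by $m^2$ has norm $O(\delta^2)$ on uniformly local $H^{\tau-1}$, so $q=\tilde q$.
\end{proof}

\section{A result for truncated data}
Let $q$ be a Schwartz solution. The equation for $q$ is the compatibility condition for
\begin{equation}\label{lax}
\psi_x=\begin{pmatrix}\kappa&q\\r&-\kappa\end{pmatrix}\psi,\qquad\psi_t=V\psi,\qquad V=i\begin{pmatrix}2\kappa^2-qr&2\kappa q+q_x\\2\kappa r-r_x&qr-2\kappa^2\end{pmatrix}.
\end{equation}
Recall the Jost solutions, see \cite{FT}. For $\re\kappa>0$, the system \eqref{lax} has unique solutions
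\[
e^{\kappa x+2i\kappa^2t}\mu^-(t,x,\kappa),\qquad e^{-\kappa x-2i\kappa^2t}\mu^+(t,x,\kappa)
\]
with $\mu^-\to e_1$ as $x\to-\infty$ and $\mu^+\to e_2$ as $x\to+\infty$. They are analytic in $\kappa$, and $\mu^-\to e_1$, $\mu^+\to e_2$ as $|\kappa|\to\infty$. The Wronskian $\mathcal W(\kappa)=\det(\mu^-,\mu^+)$ does not depend on $(t,x)$.

Put $m=\mu_2^-/\mu_1^-$ and $n=\mu_1^+/\mu_2^+$. When Lemma \ref{l2} applies, this $m$ is $m[q]$, because $(1,m[q])\exp\int_{-\infty}^xqm[q]$ has the defining properties of $\mu^-$. Replacing $q(x)$ by $-r(-x)$ exchanges $m$ and $n$ up to reflection, so every fixed time estimate for $m$ has a counterpart for $n$. Define
\[
Q^-=|\mu_1^-|^2-\sigma|\mu_2^-|^2,\qquad Q^+=|\mu_2^+|^2-\sigma|\mu_1^+|^2,\qquad g^\pm=\tfrac\sigma2\log Q^\pm,\qquad G=\sigma\log|\mathcal W|.
\]
By \eqref{lax}, $\partial_xQ^-=4\sigma\re\kappa\,|\mu_2^-|^2$. Thus $Q^-\ge1$ if $\sigma=1$, and $0<Q^-\le1$ if $\sigma=-1$. The same holds for $Q^+$. Where $\mu^-_1\neq0$,
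\begin{equation}\label{gx}
\partial_xg^-=2\re\kappa\cdot w,\qquad w=\frac{|m|^2}{1-\sigma|m|^2}.
\end{equation}
The identity $|\mathcal W|^2-Q^-Q^+=\sigma|\mu_2^-\bar\mu_2^+-\sigma\mu_1^-\bar\mu_1^+|^2$ now gives, for both signs,
\begin{equation}\label{gG}
g^\pm\ge0,\qquad g^++g^-\le G.
\end{equation}
Moreover, \emph{$g^\pm$ is superharmonic in $\kappa$}. Indeed, if $\sigma=-1$ then $g^-=-\log|\mu^-|$. If $\sigma=1$, then $\mu_1^-\ne0$, $|m|<1$, and $g^-=\log|\mu_1^-|-\sum_{j\ge1}|m|^{2j}/(2j)$.

Unless $x$ is displayed, we evaluate at $x=0$ and write $\mu^\pm(t)$, $g^\pm(t)$. Let $\Phi(t,\kappa)$ solve $\Phi_t=V\Phi$, $\Phi(0)=\Id$. It is entire in $\kappa$, and $\log|\Phi|\le C_{q,t}(1+|\kappa|^2)$. Since $\det\Phi=1$, we have $|\Phi^{-1}|=|\Phi|$ in the operator norm. The form of $V$ gives
\begin{equation}\label{sym}
\Phi(t,-\bar\kappa)=\mathcal J\,\overline{\Phi(t,\kappa)}\,\mathcal J^{-1},\qquad\mathcal J=\begin{pmatrix}0&1\\\sigma&0\end{pmatrix}.
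\end{equation}
With $\Lambda=\operatorname{diag}(e^{2i\kappa^2t},e^{-2i\kappa^2t})$,
\begin{equation}\label{PhiM}
(\mu^-(t),\mu^+(t))\Lambda=\Phi\,(\mu^-(0),\mu^+(0)).
\end{equation}
We normalize the two columns by setting
\begin{equation}\label{M}
M(t)=\Big(\frac{\mu^-(t)}{\mu_1^-(0)},\frac{\mu^+(t)}{\mu_2^+(0)}\Big),\qquad\text{so that}\qquad M(0)=\begin{pmatrix}1&n\\m&1\end{pmatrix},\quad\Phi=M(t)\Lambda M(0)^{-1}.
\end{equation}

Fix $0<\epsilon<\frac12$ and $A,T\ge1$. Constants may depend on these. Let $\alpha=\epsilon/24$, let $k\ge6/\alpha$ be a multiple of $4$, and put
\[
\eta=\frac\pi{3k},\qquad\Sigma_\rho=\{|\kappa|\ge\rho,\ |\arg\kappa|\le\tfrac\pi2-\eta\},\qquad\Omega_\rho=\mathbb C\setminus(\Sigma_\rho\cup-\Sigma_\rho).
\]
Thus $\Omega_\rho$ is the union of a disc and two thin sectors around the imaginary axis. In the thin sectors,
\begin{equation}\label{thin}
\re\kappa^2\le-\tfrac12|\kappa|^2,\qquad\re\kappa^4\ge\tfrac12|\kappa|^4,\qquad\re\kappa^k\ge\tfrac12|\kappa|^k.
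\end{equation}

\begin{theorem}\label{t3}
Let $q_0$ be Schwartz with $\|q_0\|_{X^\epsilon}\le A$, and let $q$ be the solution with data $\chi(x/L)q_0$. Put $K=L^{1-\alpha}$. There is $C=C(A,T,\epsilon)$ such that, for $L\ge C$,
\begin{equation}
|M(t,\kappa)-\Id|\le C(K/|\kappa|)^\epsilon,\qquad|t|\le T,\quad\kappa\in\Sigma_{CK}.
\end{equation}
\end{theorem}

The proof uses two lemmas on analytic functions.

\begin{lemma}\label{l3}
If $\log|\Phi|\le B|\kappa|^2$ on $\Sigma_\rho$, then $\log|\Phi|\le3B(|\kappa|^2+\rho^2)$ on $\mathbb C$.
\end{lemma}

\begin{proof}
By \eqref{sym} the hypothesis also holds on $-\Sigma_\rho$. For $\delta'>0$, consider the subharmonic function $\log|\Phi|+2B\re\kappa^2-\delta'\re\kappa^4$. By \eqref{thin}, it is at most $3B\rho^2+\delta'\rho^4$ on $\partial\Omega_\rho$, and it tends to $-\infty$ at infinity in $\Omega_\rho$. Apply the maximum principle and let $\delta'\to0$.
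\end{proof}

\begin{lemma}\label{l4}
Let $K>0$, and let $\nu=(\nu_1,\nu_2)$ be analytic for $\re\kappa>0$, with $\nu\to e_1$ at infinity. Suppose that
\[
\big||\nu_1|^2-\sigma|\nu_2|^2-1\big|\lesssim(K/|\kappa|)^{2\epsilon}\qquad\text{for }|\kappa|\ge K,\quad|\arg\kappa|\le\tfrac{\pi-\eta}2.
\]
Then $|\nu-e_1|\lesssim(K/|\kappa|)^\epsilon$ on $\Sigma_{CK}$, for $C$ large.
\end{lemma}

\begin{proof}
Let $F=\nu$ if $\sigma=-1$, and $F=(1/\nu_1,\nu_2/\nu_1)$ if $\sigma=1$. In the second case $|\nu_1|^2\ge\frac12$ for $|\kappa|\gg K$, and $|F|^2-1=(1-|\nu_1|^2+|\nu_2|^2)/|\nu_1|^2$. So in both cases $F$ is analytic and $|F|^2=1+O((K/|\kappa|)^{2\epsilon})$ in the part of the sector where $|\kappa|\gg K$. For $\kappa\in\Sigma_{CK}$ and $\rho=\eta|\kappa|/10$, Parseval's identity gives
\[
\rho^2|F'(\kappa)|^2\le\frac1{2\pi}\int_0^{2\pi}|F(\kappa+\rho e^{i\theta})|^2d\theta-|F(\kappa)|^2\lesssim(K/|\kappa|)^{2\epsilon}.
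\]
Integrating $F'$ along the ray from $\kappa$ to infinity yields $F=e_1+O((K/|\kappa|)^\epsilon)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $\tau\in(\frac12,\frac12+\epsilon)$, and let
\[
\Gamma=\{|\kappa|\ge L^{1/6},\ \re\kappa\ge L^{-\alpha}|\kappa|\},\qquad E=K/|\kappa|+(K/|\kappa|)^{2\epsilon}.
\]
For large $L$, the set $\Gamma$ contains all $\kappa$ with $|\kappa|\ge L^{1/6}$ and $|\arg\kappa|\le\frac{\pi-\eta}2$.

\emph{Step 1: the initial time.} We claim that there are constants $0\le c^\pm\lesssim L$ such that, on $\Gamma$,
\begin{equation}\label{init}
g^\pm(0)=c^\pm\re\frac1\kappa+O(E),\qquad G=(c^++c^-)\re\frac1\kappa+O(E).
\end{equation}
Put $Y=(L/|\kappa|)^{1/2}+(L/|\kappa|)^\epsilon$. Then $L^{-\alpha}Y^2\lesssim E$ and $|\kappa|^{-\epsilon}\le L^{-\epsilon}Y$. Take $\lambda,D$ as in Lemma \ref{l2}, so that $D\le L^\alpha$. At $t=0$, Lemma \ref{l1} gives
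\[
D\sup a_\lambda\lesssim L^{2\alpha}|\kappa|^{-\epsilon}\le L^{-2\alpha},\qquad D\lambda^{1/2}\|a_\lambda\|_{L^2}\lesssim L^{2\alpha}Y.
\]
So Lemma \ref{l2} applies, and
\begin{equation}\label{m0}
\sup_x|m|^2\lesssim\min(L^{-4\alpha},E),\qquad\lambda^{1/2}\|m-\Res_\kappa r\|_{L^2}\lesssim L^{-2\alpha}Y.
\end{equation}
Let $r_0=P_{\le N_0}r$ with $N_0\sim L^{1/12}$. By \eqref{trunc}, $\|r_0\|_{L^2}^2\lesssim L$. For $\kappa\in\Gamma$ and real $\xi$ we have $|2\kappa+i\xi|\gtrsim L^{-\alpha}(|\kappa|+|\xi|)$. So Plancherel's theorem and \eqref{trunc} give
\[
\begin{aligned}
|\kappa|^{1/2}\Big\|\Res_\kappa r-\frac{r_0}{2\kappa}\Big\|_{L^2}&\lesssim L^\alpha|\kappa|^{1/2}\Big(\frac{N_0L^{1/2}}{|\kappa|^2}+\sum_{N>N_0}\frac{(L+N)^{1/2}N^{-\epsilon}}{|\kappa|+N}\Big)\\
&\lesssim L^\alpha\big(L^{-1/12}Y+N_0^{-\epsilon}Y+|\kappa|^{-\epsilon}\big)\lesssim L^{-\alpha}Y.
\end{aligned}
\]
Also $|\kappa|^{1/2}\|r_0/2\kappa\|_{L^2}\lesssim Y$. Inserting these bounds in \eqref{gx},
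\[
g^-(0)=2\re\kappa\int_{-\infty}^0w\,dx=c^-\re\frac1\kappa+O(L^{-\alpha}Y^2),\qquad c^-=\frac12\int_{-\infty}^0|r_0|^2dx.
\]
The function $g^+$ is treated in the same way. Finally,
\[
G-g^+(0)-g^-(0)=\frac\sigma2\log\frac{|1-mn|^2}{(1-\sigma|m|^2)(1-\sigma|n|^2)}=O(E)
\]
by \eqref{m0}. This proves \eqref{init}.

\emph{Step 2: a crude bound on $\Phi$.} We first show that for $|t|\le T$ and $\kappa\in\Gamma$,
\begin{equation}\label{mug}
\log|\mu^\pm(t)|=\sigma g^\pm(t)+O(\log(L+|\kappa|)).
\end{equation}
For $\sigma=-1$ there is no error term. Let $\sigma=1$. By \eqref{gG} and \eqref{init}, $0\le g^-(t)\lesssim(L/|\kappa|)^{2\epsilon}$ when $\kappa\in\Gamma$ and $|\kappa|\ge L$. Lemma \ref{l4}, with $L$ in place of $K$, shows that $|m(t)|\le\frac12$ at a real point $\kappa_1\sim L$. Apply Harnack's inequality in the half plane to the positive harmonic functions $1-\re(e^{i\theta}m)$. This gives
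\[
1-|m(t)|\gtrsim\frac{\kappa_1\re\kappa}{|\kappa+\kappa_1|^2}\gtrsim(L+|\kappa|)^{-2}\qquad\text{on }\Gamma.
\]
Since $|\mu^-|^2=Q^-(1+|m|^2)/(1-|m|^2)$, we obtain \eqref{mug} for $\mu^-$, and likewise for $\mu^+$.

On $\Gamma$ we have $0\le g^\pm(t)\le G=|\log|\mathcal W||\lesssim1+L/|\kappa|$. So \eqref{PhiM} and \eqref{mug} give
\[
\log|\Phi|\lesssim|\kappa|^2+L/|\kappa|+\log(L+|\kappa|)\lesssim|\kappa|^2\qquad\text{on }\Sigma_{L^{1/3}}.
\]
By Lemma \ref{l3},
\begin{equation}\label{crude}
\log|\Phi|\lesssim|\kappa|^2+L^{2/3}\qquad\text{on }\mathbb C.
\end{equation}

\emph{Step 3: the minimum principle.} Let $\rho=L^{1/6}$ and $h=c^\pm\re\frac1\kappa-g^\pm(t)$. This function is subharmonic, and $h\le c^\pm\re\frac1\kappa$.

Consider the semicircle $|\kappa|=\rho$, $\re\kappa>0$. At its points in $\Gamma$, \eqref{PhiM}, \eqref{mug} and \eqref{crude} give $|g^\pm(t)-g^\pm(0)|\lesssim L^{2/3}$. So by \eqref{init}, $h\le C(L^{2/3}+E)\le C'K/\rho$ there. At its other points, $h\le c^\pm L^{-\alpha}/\rho\le C'K/\rho$. On the imaginary axis outside the disc, and at infinity, $\limsup h\le0$. Comparing $h$ with the harmonic measure of the semicircle,
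\[
h\le C'\frac K\rho\cdot\frac2\pi\arg\frac{\kappa+i\rho}{\kappa-i\rho}\lesssim\frac K{|\kappa|},\qquad|\kappa|>\rho,\quad\re\kappa>0.
\]
This bounds both $g^+(t)$ and $g^-(t)$ from below. By \eqref{gG} their sum is at most $G$, which does not depend on $t$. Hence \eqref{init} gives matching upper bounds:
\begin{equation}
g^\pm(t)=c^\pm\re\frac1\kappa+O(E),\qquad\kappa\in\Gamma,\quad|t|\le T.
\end{equation}

\emph{Step 4: conclusion.} Lemma \ref{l4} now applies to $\nu(t)=e^{-\sigma c^-/\kappa}\mu^-(t)$, and gives $\nu(t)=e_1+O((K/|\kappa|)^\epsilon)$ on $\Sigma_{CK}$. The first column of $M(t)$ is $\nu(t)/\nu_1(0)$. The second column is handled in the same way, with the components exchanged.
\end{proof}

\section{A global result}
We keep the notation of Section 3. The first task is to remove the cutoff.

\begin{theorem}\label{t4}
Let $0<\epsilon<\frac12$ and $\gamma=\alpha\epsilon/3$. There is $K_0=K_0(A,T,\epsilon)$ such that every Schwartz solution with $\|q(0)\|_{X^\epsilon}\le A$ satisfies
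\begin{equation}\label{Mglobal}
|M(t,\kappa)-\Id|\lesssim|\kappa|^{-\gamma},\qquad|t|\le T,\quad\kappa\in\Sigma_{K_0}.
\end{equation}
\end{theorem}

For two Schwartz solutions $q,\tilde q$ and a time $|t|\le T$, consider the entire function $\Pi=\Phi\tilde\Phi^{-1}$. By \eqref{M},
\begin{equation}\label{Pi}
\Pi=M(t)\Delta\tilde M(t)^{-1},\qquad\Delta=\Lambda M(0)^{-1}\tilde M(0)\Lambda^{-1}.
\end{equation}
Wherever $|M(0)-\Id|\le\frac12$,
\begin{equation}\label{Delta}
|\Delta-\Id|\le2e^{4T|\kappa|^2}|M(0)-\tilde M(0)|.
\end{equation}

\begin{lemma}\label{l5}
Let $0<\beta\le1$ and $C_1\ge1$. Let $R$ be large, depending on $\beta,C_1,T,\epsilon$, and put $K=R^{1-\alpha}$. Suppose that on $\Sigma_{C_1K}$ the matrices $M(0),M(t),\tilde M(0),\tilde M(t)$ are within $C_1(K/|\kappa|)^\beta$ of $\Id$. Suppose also that $|\Delta-\Id|\le1/R$ on $\Sigma_{C_1K}\cap\{|\kappa|\le R\}$. Then, with a constant independent of $R$,
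\[
|\Pi-\Id|\lesssim R^{-\alpha\beta/3}\qquad\text{for }|\kappa|\le R^{1-2\alpha/3}.
\]
\end{lemma}

\begin{proof}
Choose $\rho\sim K$ so that the four matrices are within $\frac12$ of $\Id$ on $\Sigma_\rho$. By \eqref{M} and Lemma \ref{l3}, $\log|\Pi|\le BR^2$ for $|\kappa|\le R$, where $B\lesssim1$. By \eqref{Pi} and \eqref{sym}, $|\Pi|\lesssim1$ on $\pm\Sigma_\rho\cap\{|\kappa|\le R\}$.

On $\Omega_\rho\cap\{|\kappa|<R\}$, consider the subharmonic function
\[
\log|\Pi|-2BR^2\re(\kappa/R)^k.
\]
By \eqref{thin} it is at most $0$ on the outer arcs, and bounded above on the straight sides. It is bounded above on the inner arcs because $R^2(\rho/R)^k\lesssim1$. The maximum principle and $k\alpha/3\ge2$ now give $|\Pi|\lesssim1$ on the whole disc $|\kappa|\le R^{1-\alpha/3}$.

Let $\kappa_1=R^{1-2\alpha/3}$. Cauchy's estimate gives $|\Pi(\kappa)-\Pi(\kappa_1)|\lesssim R^{-\alpha/3}$ for $|\kappa|\le\kappa_1$. By \eqref{Pi}, $|\Pi(\kappa_1)-\Id|\lesssim R^{-\alpha\beta/3}$.
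\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $q^L$ be the solution with data $\chi(x/L)q(0)$. We compare $q^{2L}$ with $q^L$, marking the objects that belong to $q^L$ with a tilde. By Lemmas \ref{l1} and \ref{l2}, we may choose $K_0$, independent of $L$, so that on $\Sigma_{K_0}$ we have $\re\kappa\ge2$ and, at $t=0$, $|m|,|n|,|\tilde m|,|\tilde n|\le\frac14$ for all $x$.

The two data agree on $[-L,L]$. So at $t=0$ the Wronskian $e^{2\kappa x}\mu_1^-\tilde\mu_1^-(m-\tilde m)$ is constant on this interval. We have $\log|\mu_1^-|=\sigma g^-+O(1)$, and by \eqref{gx} the function $g^-$ varies by at most $\frac12L\re\kappa$ on $[-L,0]$. The same is true of $\tilde\mu_1^-$ and $\tilde g^-$. Hence $|m-\tilde m|\lesssim e^{-L\re\kappa}$ at $x=0$, and likewise for $n-\tilde n$. Put $R=L\sin\eta/(8T)$. By \eqref{Delta},
\[
|\Delta_L-\Id|\lesssim e^{-L\re\kappa/2}\le e^{-L},\qquad\kappa\in\Sigma_{K_0},\quad|\kappa|\le R.
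\]
For large $L$, Theorem \ref{t3} supplies the other hypothesis of Lemma \ref{l5}, with $\beta=\epsilon$. Therefore, for $\kappa\in\Sigma_{K_0}$ with $|\kappa|\le R^{1-2\alpha/3}$,
\begin{equation}\label{double}
M^{2L}(t)=\Pi_LM^L(t)\Delta_L^{-1},\qquad|\Pi_L-\Id|+|\Delta_L-\Id|\lesssim L^{-\gamma}.
\end{equation}

Enlarge $K_0$ if necessary. Given $\kappa\in\Sigma_{K_0}$, let $L_*$ be the least dyadic $L$ with $|\kappa|\le R^{1-2\alpha/3}$. Then $|\kappa|\sim L_*^{1-2\alpha/3}$, so Theorem \ref{t3} gives $M^{L_*}(t)=\Id+O(L_*^{-\gamma})$. Iterating \eqref{double} shows that $M^L(t)=\Id+O(L_*^{-\gamma})$ uniformly in $L\ge L_*$.

As $L\to\infty$, we have $q^L\to q$ in $C([-T,T];H^2)$, so $\Phi^L\to\Phi$. Also $M^L(0)\to M(0)$ by Lemma \ref{l2}. Thus $M^L(t)\to M(t)$ by \eqref{M}, and \eqref{Mglobal} follows since $L_*\ge|\kappa|$.
\end{proof}

Next we pass from the Jost solutions back to $q$.

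\begin{theorem}\label{t5}
Let $0<\epsilon<1$. Then \eqref{bound} holds for all Schwartz solutions.
\end{theorem}

\begin{proof}
Apply Theorem \ref{t4} with $\min(\epsilon,\frac14)$ in place of $\epsilon$, to all translates of $q$. For real $\kappa\ge K_0$, $|t|\le T$ and all $x$, we get
\begin{equation}\label{point}
|m(t,x,\kappa)|+\Big|\frac{\mu_1^-(t,x,\kappa)}{\mu_1^-(0,x,\kappa)}-1\Big|\lesssim\kappa^{-\gamma}.
\end{equation}
We may assume that $K_0\ge2$ is dyadic and that the left side is at most $\frac12$. Put $\beta=\gamma/2$, and fix $\tau\in(\frac12,\frac12+\beta)$. A subscript on $m$ or $w$ will denote the value of $\kappa$.

\emph{Step 1: smallness at small scales.} By \eqref{point}, $g^-(t,x)-g^-(0,x)=O(\kappa^{-\gamma})$. Integrate \eqref{gx} over an interval of length $\ell$, and use \eqref{a2} and \eqref{mbound} at $t=0$. This gives
\begin{equation}\label{mL2}
\lambda^{1/2}\|m_\lambda(t)\|_{[\ell]}\lesssim B(\ell,\lambda):=(\ell/\lambda)^{1/2}+\lambda^{-\beta},\qquad\lambda\ge K_0.
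\end{equation}
Fix $t$ and a small constant $\delta_1\le\delta$, and let $a_\lambda=a_\lambda[q(t)]$. Let $K\ge K_0$ be the least dyadic number such that $\sup a_\lambda\le\delta_1$ for all $\lambda\ge K$. Set
\[
Z=\sup_{\lambda\ge K}\ \sup_{0<\ell<\infty}\ \lambda^{1/2}\|a_\lambda\|_{[\ell]}/B(\ell,\lambda).
\]
Both $K$ and $Z$ are finite by \eqref{a2}, since $q(t)$ is Schwartz. For $N\ge K$, write $P_{\le N}r=P_{\le N}(2N+\partial_x)\Res_Nr$. By \eqref{mbound} and \eqref{mL2},
\begin{equation}\label{low}
N^{-1/2}\|P_{\le N}q\|_{[\ell]}\lesssim N^{1/2}\|\Res_Nr\|_{[\ell]}\lesssim(1+\delta_1^2Z)B(\ell,N).
\end{equation}
Inserting this in \eqref{env} gives $Z\lesssim1+\delta_1^2Z$. So $Z\lesssim1$ if $\delta_1$ is small, and then $\sup a_\lambda\lesssim\lambda^{-\beta}$ for $\lambda\ge K$.

In particular $\sup a_{K/2}\lesssim K^{-\beta}$. By minimality, $K$ is bounded by a dyadic number $K_1=K_1(A,T,\epsilon)$. We conclude that for $\lambda\ge K_1$ and $|t|\le T$, Lemma \ref{l2} applies with $\kappa=\lambda$, and
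\begin{equation}\label{F}
\lambda\|a_\lambda\|_{[\lambda]}^2\lesssim1,\qquad F_\lambda:=\sup_{|t|\le T}\ \sup_{|I|=\lambda}\lambda\int_Ia_\lambda^4\,dy\lesssim\lambda^{-2\beta}.
\end{equation}
By \eqref{low}, we also have $\|P_{\le K_1}q(t)\|_{[K_1]}\lesssim1$.

\emph{Step 2: the bound in $X^\epsilon$.} We claim that for $0<\epsilon_1\le\epsilon$,
\begin{equation}\label{claim}
F_\lambda\lesssim\lambda^{-2\epsilon_1}\ \text{ for all }\lambda\ge K_1\quad\Longrightarrow\quad\sup_{|t|\le T}\|q(t)\|_{X^{\epsilon_1}}\lesssim1.
\end{equation}
By \eqref{F}, the hypothesis holds for $\epsilon_1=\beta$. If the conclusion holds for some $\epsilon_1\ge\beta$, then \eqref{a4}, with exponent $\min(\epsilon_1,\epsilon/2)$, gives the hypothesis for $\min(2\epsilon_1,\epsilon)$. So finitely many applications of \eqref{claim} reach $\epsilon$.

For real $\kappa$, the second equation in \eqref{lax} gives $\partial_tQ^-=-8\kappa\im(q\mu_2^-\bar\mu_1^-)$. By \eqref{ric}, $\im(\bar mm_x)=-\sigma(1+\sigma|m|^2)\im(qm)$. Together with \eqref{gx}, these give the conservation law
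\begin{equation}
\partial_tw_\kappa=\partial_xj_\kappa,\qquad j_\kappa=\frac{2\im(\bar m_\kappa\partial_xm_\kappa)}{1-|m_\kappa|^4}.
\end{equation}
Let $v=\Res_\lambda\Res_{2\lambda}r$. Then $\Res_\lambda r=4\lambda v+v_x$, $\Res_{2\lambda}r=2\lambda v+v_x$, and $\lambda|v|+|v_x|\lesssim a_\lambda$. Replacing $m_\kappa$ by $\Res_\kappa r$ and using Lemma \ref{l2},
\begin{equation}\label{ej}
\begin{aligned}
4w_{2\lambda}-w_\lambda&=3|v_x|^2+4\lambda\partial_x|v|^2+O(a_\lambda^4),\\
4j_{2\lambda}-j_\lambda&=6\im(\bar v_xv_{xx})+8\lambda\partial_x\im(\bar vv_x)+j^{(4)}.
\end{aligned}
\end{equation}
Here $j^{(4)}$ is a linear combination, for $\kappa=\lambda,2\lambda$, of the terms
\[
\im\Big[\Big(\frac{\bar m}{1-|m|^4}-\overline{\Res_\kappa r}\Big)m_x+\overline{\Res_\kappa r}\,\partial_x(m-\Res_\kappa r)\Big].
\]
Let $\phi=\chi((x-y)/\lambda)$. Use a smooth partition of unity at scale $1/\lambda$, rescale each piece, and pair $H^\tau$ with $H^{\tau-1}$. By the $H^\tau$ bounds of Lemma \ref{l2}, each piece contributes $O(a_\lambda^4)$ to $\lambda\int\phi_xj^{(4)}$. Hence $|\lambda\int\phi_xj^{(4)}|\lesssim F_\lambda$.

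Test the conservation laws against $\lambda\phi$. After an integration by parts, the total derivatives in \eqref{ej} contribute $O(\lambda^{-1}\|a_\lambda\|_{[\lambda]}^2)=O(\lambda^{-2})$. Therefore
\begin{equation}\label{energy}
\lambda\int\phi|v_x(t)|^2dx=\lambda\int\phi|v_x(0)|^2dx-2\int_0^t\!\!\int\lambda\phi_x\im(\bar v_xv_{xx})\,dx\,dt'+O(F_\lambda+\lambda^{-2}).
\end{equation}
By \eqref{basic},
\[
\|P_Nv_x\|_{[\lambda]}\lesssim N^{1-\epsilon_1}(\lambda+N)^{-3/2}\|q\|_{X^{\epsilon_1}}.
\]
Let $\tilde\phi=\chi((x-y)/2\lambda)$. Summing in $N$, and using $0<\epsilon_1<1$,
\[
\lambda^{1/2}\|v_x\|_{[\lambda]}+\|\tilde\phi v_x\|_{H^{1/2}}\lesssim\sum_N(\lambda+N)^{1/2}\|P_Nv_x\|_{[\lambda]}\lesssim\lambda^{-\epsilon_1}\|q\|_{X^{\epsilon_1}}.
\]
The inner integral in \eqref{energy} is $O(\|\tilde\phi v_x\|_{H^{1/2}}^2)$. In the other direction, $\|P_\lambda q\|_{[\lambda]}\lesssim\lambda\|v_x\|_{[\lambda]}$. Multiply \eqref{energy} by $\lambda^{2\epsilon_1}$ and take the supremum over $y$ and $\lambda\ge K_1$. The lower frequencies were bounded in Step 1, so
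\[
\|q(t)\|_{X^{\epsilon_1}}^2\lesssim1+\Big|\int_0^t\|q(t')\|_{X^{\epsilon_1}}^2dt'\Big|.
\]
Gronwall's inequality proves \eqref{claim}.

\emph{Step 3: the space-time bound.} Take $\kappa=K_0$. By \eqref{lax} and \eqref{ric},
\[
\partial_t\log\mu_1^-=i\big((qm)_x+(qm)^2+4\kappa qm-2\sigma|q|^2\big).
\]
Multiply by $\chi_y^2$ and integrate over $[-T,T]\times\R$. The left side contributes $O(1)$ by \eqref{point}. Since $|m|\le\frac12$,
\[
2\iint\chi_y^2|q|^2\le C+\frac14\iint\chi_y^2|q|^2+C\iint\chi_y|q|.
\]
The Cauchy--Schwarz inequality completes the proof of \eqref{bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2} and Theorem \ref{t1}{\rm(a)}]
Let $q_j,\tilde q_j$ be Schwartz solutions whose data are bounded in $X^\epsilon$ and have the same limit in $\D$, and let $|t_j|\le T$. We claim that
\begin{equation}\label{cauchy}
q_j(t_j)-\tilde q_j(t_j)\to0\qquad\text{in }\D.
\end{equation}
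For this we may decrease $\epsilon$, so assume $\tau-\frac12<\epsilon<\frac12$. By Theorem \ref{t5} and compactness, we may also assume that $q_j(t_j)\to q_*$ and $\tilde q_j(t_j)\to\tilde q_*$ in $H^{\tau-1}_{\loc}$, with $q_*,\tilde q_*\in X^\epsilon$.

By Lemma \ref{l2} and \eqref{Delta}, $\Delta_j\to\Id$ uniformly on bounded subsets of $\Sigma_{K_0}$. So by Theorem \ref{t4}, for each large $R$ the hypotheses of Lemma \ref{l5} hold, with $\beta=\gamma$, once $j$ is large. Hence $\Pi_j\to\Id$ locally uniformly. By \eqref{Pi}, $M_j(t_j)-\tilde M_j(t_j)\to0$ at a fixed large dyadic value of $\kappa$. Since $m=M_{21}/M_{11}$, Lemma \ref{l2} gives $m[q_*](0)=m[\tilde q_*](0)$. The same argument applied to translates gives $m[q_*]=m[\tilde q_*]$ everywhere. By injectivity $q_*=\tilde q_*$, which proves \eqref{cauchy}.

Let $u_0\in X^\epsilon$. By \eqref{trunc}, the Schwartz functions $\chi(x/N)P_{\le N}u_0$ have norms $\lesssim\|u_0\|_{X^\epsilon}$, and they converge to $u_0$ in $\D$. By \eqref{cauchy}, the corresponding solutions are Cauchy in $C([-T,T];H^{\tau-1}_{\loc})$, and the limit is the same for every bounded approximating sequence. Call the limit $S(t)u_0$.

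Property (i) follows from Theorem \ref{t5} by weak lower semicontinuity. Property (ii) follows from \eqref{cauchy}, after replacing each $u_{0,j}$ by a sufficiently good Schwartz approximation. It also forces uniqueness. By (i) and (ii), the group law and translation invariance pass from Schwartz data to $X^\epsilon$.

Let $\mathcal B$ be a closed ball in $X^\epsilon$, centered at $0$, with the compact metrizable topology of $\D$. For each $N$, the map $(t,u_0)\mapsto P_NS(t)u_0\in L^2([0,N])$ is continuous on $[-T,T]\times\mathcal B$, hence uniformly continuous. By translation invariance, it is then uniformly continuous into $\|\cdot\|_{[N]}$ when $\mathcal B$ carries the $X^{\epsilon'}$ distance. By (i), the frequencies above $N$ contribute $O(N^{\epsilon'-\epsilon})$ to the $X^{\epsilon'}$ norm. This proves the uniform continuity.

If $\epsilon>2/3$, then $X^\epsilon\subset H^s_{\loc}$ for some $s>1/6$. So the approximating solutions converge in $C([-T,T];L^3_{\loc})$, and we may pass to the limit in \eqref{nls}. This proves Theorem \ref{t2}. Theorem \ref{t1}(a) follows from it and \eqref{embed}.
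\end{proof}

\section{An ill-posedness result}
It remains to prove Theorem \ref{t1}(b). We first compute the effect of a single wave train.

\begin{lemma}\label{l6}
Let $v$ be a Schwartz solution of \eqref{nls}, and let $\varphi\in C_c^\infty(\R)$ be real. Let $u_N$ be the solution with data $v(0)+\varphi(x/N)e^{iNx}$. Then for every $T$,
\[
\lim_{N\to\infty}\sup_{|t|\le T}\|\langle x\rangle^{-1}(u_N-e^{i\vartheta(t)}v)\|_{H^{-1}}=0,\qquad\vartheta(t)=-2\sigma\int_0^t\varphi(-2t')^2dt'.
\]
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the Wiener algebra, with norm $\|\hat f\|_{L^1}$. Put
\[
B(t,y)=\varphi(y-2t)e^{-i\sigma t\varphi(y-2t)^2},\qquad b=B(t,x/N),\qquad\zeta=e^{i(Nx-N^2t)},\qquad z=e^{i\vartheta}v.
\]
Then $U=z+b\zeta$ has the same data as $u_N$, and is bounded in $\mathcal A$ uniformly in $N$. Since $B_t+2B_y=-i\sigma|B|^2B$,
\[
iU_t+U_{xx}-\sigma|U|^2U=b_{xx}\zeta+2\sigma(|B(t,0)|^2-|b|^2)z-\sigma\big(2|z|^2b\zeta+z^2\bar b\zeta^{-1}+b^2\bar z\zeta^2\big).
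\]
We have $\|b_{xx}\|_{\mathcal A}\lesssim N^{-2}$. As $z$ is Schwartz, replacing $b$ by $B(t,0)$ in the other terms costs $O(1/N)$ in $\mathcal A$. What remains is a sum of terms $H_l\zeta^l$, $l\in\{-1,1,2\}$, where $H_l$ is smooth in $t$, Schwartz in $x$, and independent of $N$. Integrating by parts in time,
\[
\sup_{|t|\le T}\Big\|\int_0^te^{i(t-t')\partial_{xx}}(H_l\zeta^l)\,dt'\Big\|_{\mathcal A}\lesssim\int\frac{\langle\xi\rangle^{-2}\,d\xi}{\langle\xi^2+2lN\xi+(l^2-l)N^2\rangle}.
\]
This tends to $0$ by dominated convergence. The linear flow is an isometry of the algebra $\mathcal A$, so Gronwall's inequality and a continuity argument give $u_N-U\to0$ in $C([-T,T];\mathcal A)$. Finally, $\mathcal A\subset L^\infty$ and $\|\langle x\rangle^{-1}b\zeta\|_{H^{-1}}\lesssim1/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}{\rm(b)}]
It suffices to take $s=-1/p$. Choose a real $\varphi\in C_c^\infty((-2T,-T))$ with $\int\varphi^2=\pi$. Then $e^{i\vartheta(t)}=-1$ for $t\ge T$. Let $u_j$ be the solution with data
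\[
v(0)+j^{-1/2}\sum_{l=1}^j\varphi(x/N_l)e^{iN_lx}.
\]
We choose $N_1,\dots,N_j$ successively, with $N_{l+1}\ge2N_l$. At each stage we apply Lemma \ref{l6}, with $j^{-1/2}\varphi$ in place of $\varphi$, to the Schwartz solution from the previous stage. Each stage contributes a factor $e^{i\vartheta/j}$ and an error as small as we like. So we can arrange that
\[
\sup_{|t|\le j}\|\langle x\rangle^{-1}(u_j-e^{i\vartheta(t)}v)\|_{H^{-1}}\le1/j.
\]
Thus $u_j(t)\to-v(t)$ in $\D$ for $t\ge T$.

The symbol $\langle\xi\rangle^{-1/p}$ is Lipschitz, so the Hausdorff--Young inequality gives
\[
(1-\partial_x^2)^{-1/(2p)}\big(\varphi(x/N)e^{iNx}\big)=\langle N\rangle^{-1/p}\varphi(x/N)e^{iNx}+O_{L^p}(N^{1/p-1}).
\]
For $N=N_1,\dots,N_j$, the main terms have disjoint supports and bounded $L^p$ norms, and the errors are summable. Hence
\[
\|u_j(0)-v(0)\|_{W^{-1/p,p}}\lesssim j^{1/p-1/2},
\]
which tends to $0$ because $p>2$.
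\end{proof}

\begin{thebibliography}{KWXZ26}

\bibitem[Ben01]{Ben} C. Bennewitz. A proof of the local Borg--Marchenko theorem. \emph{Comm. Math. Phys.}, 218:131--132, 2001.

\bibitem[Caz03]{Caz} T. Cazenave. \emph{Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem[CCT03]{CCT} M. Christ, J. Colliander, and T. Tao. Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations. \emph{Amer. J. Math.}, 125, 2003.

\bibitem[DSS21]{DSS} B. Dodson, A. Soffer, and T. Spencer. Global well-posedness for the cubic nonlinear Schr\"odinger equation with initial data lying in $L^p$-based Sobolev spaces. \emph{J. Math. Phys.}, 62, 2021. arXiv:2012.14355.

\bibitem[FKRS11]{FKRS} B. Fritzsche, B. Kirstein, I. Ya. Roitberg, and A. L. Sakhnovich. Recovery of Dirac system from the rectangular Weyl matrix function. arXiv:1106.1263.

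\bibitem[FT87]{FT} L. D. Faddeev and L. A. Takhtajan. \emph{Hamiltonian methods in the theory of solitons}. Springer, 1987.

\bibitem[GO18]{GO} Z. Guo and T. Oh. Non-existence of solutions for the periodic cubic NLS below $L^2$. \emph{Int. Math. Res. Not.}, 2018.

\bibitem[HKV24]{HKV} B. Harrop-Griffiths, R. Killip, and M. Vi\c san. Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$. \emph{Forum Math. Pi}, 12, 2024.

\bibitem[Hya25]{Hy} R. Hyakuna. Global well-posedness for the 1D cubic nonlinear Schr\"odinger equation in $L^p$, $p>2$. arXiv:2506.08554.

\bibitem[Kla23]{K1} F. Klaus. Wellposedness of NLS in modulation spaces. \emph{J. Fourier Anal. Appl.}, 29, 2023. arXiv:2204.04957.

\bibitem[Kla26]{K2} F. Klaus. Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$. arXiv:2609.29147.

\bibitem[KVZ18]{KVZ} R. Killip, M. Vi\c san, and X. Zhang. Low regularity conservation laws for integrable PDE. \emph{Geom. Funct. Anal.}, 28, 2018.

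\bibitem[KWXZ26]{KWXZ} S. Kotani, Y. Wang, J. Xu, and S. Zhang. Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions. arXiv:2609.23324.

\bibitem[Sch22]{Sch} R. Schippa. On smoothing estimates in modulation spaces and the nonlinear Schr\"odinger equation with slowly decaying initial data. \emph{J. Funct. Anal.}, 282, 2022. arXiv:2105.02155.

\bibitem[ZS72]{ZS} V. E. Zakharov and A. B. Shabat. Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. \emph{Soviet Physics JETP}, 34:62--69, 1972.

\end{thebibliography}
\end{document}
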